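# Polynomial curvature of the limit shape in planar last-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a broad class of i.i.d. weights, with no exact solvability, we prove that the shape function of planar last-passage percolation separates from its tangent lines at a power-law rate. Consequently, in every interior direction, geodesics of length $n$ have transversal fluctuations $O(n^{1-\kappa})$ and the passage time has variance at least $cn^{\kappa}$, for some $\kappa>0$. No assumption is made on the limit shape.

## 1. Results

Let $(\omega_z)_{z\in\mathbb Z^2}$ be independent copies of a real random variable $\omega$. We write the lattice site $(i,j)$ as $(t,x)=(i+j,i)$. An up-right path then steps from $(t,x)$ to $(t+1,x)$ or $(t+1,x+1)$. Its weight $\omega(\gamma)$ is the sum of the weights of its sites, the last one excluded. The last-passage time $G(z,z')$ is the largest weight of a path from $z$ to $z'$, and maximizing paths are geodesics. The shape function
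$$g(\theta)=\lim_{n\to\infty} n^{-1}G\big(0,(n,\lfloor\theta n\rfloor)\big),\qquad \theta\in[0,1],$$
is concave, continuous and symmetric about $1/2$ [M]. We write $g'$ for its right derivative.

Let $\omega^*\le\infty$ be the essential supremum of $\omega$, and let $\vec p_c$ be the threshold of oriented site percolation. We assume throughout:

**(H1)** $\mathbb E e^{c|\omega|}<\infty$ for some $c>0$, and there is $b<\infty$ such that $\mathbb E(\omega-x)_+\le b\,\mathbb P(\omega>x)$ for all $x\ge0$.

**(H2)** $\mathbb P(\omega=\omega^*)<\vec p_c$.

Condition (H1) holds for all bounded laws, all log-concave densities, and the gamma, Poisson and negative binomial laws. Condition (H2) is automatic for continuous or unbounded weights. It is sharp up to the critical case, since $g$ has a flat segment when $\mathbb P(\omega=\omega^*)>\vec p_c$ [DL, GRS].

**Theorem 1.** For every $\delta\in(0,\frac12]$ there are $c>0$ and $p\in[2,\infty)$ such that
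$$g(\theta)\le g(\theta_0)+g'(\theta_0)(\theta-\theta_0)-c|\theta-\theta_0|^p$$
for all $\theta_0\in[\delta,1-\delta]$ and $\theta\in[0,1]$. In particular, $g$ is strictly concave.

**Theorem 2.** Let $\kappa=1/(5p)$. For all large $n$ and all $v=(n,y)$ with $y/n\in[\delta,1-\delta]$:

1. With probability at least $1-Ce^{-cn^{1/10}}$, every site $(t,x)$ of every geodesic from $0$ to $v$ satisfies $|x-ty/n|\le Cn^{1-\kappa}$.
2. $\operatorname{Var}G(0,v)\ge cn^{\kappa}$.

Alberts, Basu, Groathouse and Shen [ABGS] consider nonnegative, continuous, unbounded weights with an exponential moment. Let $\mu_t=g(\frac12+t)$, and let $\mathcal J_t$ be the upper-tail rate function of $G$ in that direction. They prove that the midpoint of the diagonal geodesic deviates by $tn$ with probability $e^{-2n\mathcal J_t(\mu_0)+o(n)}$, provided $\mu_t<\mu_0$. They verify this hypothesis only for $t$ near $1/2$. Agarwal [Ag] extended their theorem to a large deviation principle for the whole path.

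**Corollary 3.** For all $t\in(0,\frac12]$ we have $\mu_0-\mu_t\ge ct^p$ and $\mathcal J_t(\mu_0)\ge ct^{2p}$. So for weights as in [ABGS] that satisfy (H1), their theorem holds for every $t$, with a polynomial lower bound on the rate.

### Previous results

For exponential and geometric weights, $g$ is explicit; see [R] for the exponential case. For general weights, the method of Newman and Piza [NP] gives power-law bounds like those of Theorem 2 in directions where the shape is curved. Such directions exist, but this could not be checked for a prescribed direction such as the diagonal. In a prescribed direction, the best variance lower bound I know for general weights is of order $\log n$ [NP, BC].

In 2026, OpenAI [O] proved strict convexity and differentiability of the limit shape for undirected first-passage percolation with exponential weights; see [JRS2, §1.4] for subsequent work. Janjigian, Rassoul-Agha and Seppäläinen proved that $g$ is differentiable for general weights [JRS1]. They also announce a forthcoming proof of strict concavity for atomless weights, adapted from [O], under weaker tail assumptions than ours [JRS2, Remark 3.3].

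These statements about the shape are qualitative, and strict concavity alone bounds transversal fluctuations only by $o(n)$. What is new here is the power law in Theorem 1, and with it Theorem 2 in every interior direction. We do not obtain the conjectured value $p=2$.

### Outline

Upper-tail large deviations define a unit of fluctuation $u_k$ at each scale $k$. We study the cost of steering a path from anywhere in an interval into a smaller interval. This cost is always $O(u_k)$ per scale, and it is a small multiple of $u_k$ when $g$ is almost flat at scale $k$ (Section 5). But cheap steering would let paths collect rare gains, which contradicts the definition of $u_k$ (Section 6). So $g$ must bend at a positive fraction of all scales.

The main tool is Proposition 5. It is a substitute, for last-passage times with general weights, for Chen's Gaussian convexity theorem [Ch]. Two ingredients also appear in [O]: the nonnegative defect relative to a stationary cocycle, and geodesics aimed at the ends of a flat segment.

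## 2. Preliminaries

Fix $\delta$ and $\theta_0\in[\delta,1-\delta]$. Constants $c,C$ depend only on $\delta$ and the law of $\omega$. The length of a path is its number of steps. A *window* of width $W$ is a set
$$[y,y+W)_t=\{(t,x):y\le x<y+W\}.$$
Two paths cannot exchange their order without sharing a site. Ties are broken by a fixed deterministic rule.

**High and low sites.** Adding a constant to $\omega$ preserves the hypotheses and the conclusions. By (H2) we may therefore assume $0<\mathbb P(\omega>0)<\vec p_c$. Call $z$ *high* if $\omega_z>0$, and *low* otherwise.

In subcritical oriented percolation, a given site starts an open path of length $r$ with probability at most $Ce^{-cr}$ [D, AB]. Let $N(v)$ be the least number of low sites collected by a path from $0$ to $v$. Taking first $r$ and then $s$ large gives $\sum_y\mathbb Ee^{-sN((r,y))}<1$. Cutting paths into blocks of length $r$, we obtain
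$$\mathbb P(\text{some path of length } n\text{ from }0\text{ has fewer than }cn\text{ low sites})\le Ce^{-cn}.\tag{1}$$
In particular, $\max g<\omega^*$.

**Excess.** Put
$$\bar x(t,x)=x-\theta_0t,\qquad \ell(t,x)=g(\theta_0)t+g'(\theta_0)\bar x(t,x),\qquad \tau(\theta)=\ell(1,\theta)-g(\theta).$$
Then $\tau$ is convex, $0\le\tau\le C$, and $\tau(\theta_0)=0$. For a path $\gamma$ from $z$ to $z'$, define
$$A(\gamma)=\omega(\gamma)-\ell(z'-z),\qquad A(z,z')=G(z,z')-\ell(z'-z).$$
For $v=(t,y)$ with $0\le y\le t$, superadditivity gives
$$\mathbb EA(0,v)\le -t\tau(y/t)=\lim_{N\to\infty}N^{-1}\mathbb EA(0,Nv).\tag{2}$$

For $q>0$, let $I(q)=\{\theta\in[0,1]:\tau(\theta)\le q\}$, and let $h(q)$ be its length. By convexity,
$$h(1)\ge c,\qquad h(q/2)\ge \tfrac12h(q),\qquad \tau(\theta)\ge\frac q{h(q)}\operatorname{dist}(\theta,I(q)).\tag{3}$$
Theorem 1 follows once we show $h(q)\le Cq^c$.

**Defect.** We use the stationary Busemann cocycles constructed in [GRS, JR]; see also [JRS2, Theorems 3.4 and 3.5]. On a possibly extended probability space there are integrable fields $B^\theta(z,z')$, $\theta\in(0,1)$, jointly stationary with the weights, with these properties:

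- $B^\theta(z,z')+B^\theta(z',z'')=B^\theta(z,z'')$.
- $\omega_z=\min_{z'}B^\theta(z,z')$, where $z'$ ranges over the two successors of $z$.
- $\mathbb EB^\theta(0,(t,x))=g(\theta)t+g'(\theta)(x-\theta t)$.
- $B^\theta((t,x),(t,x+1))$ is nonincreasing in $\theta$.

The *defect* of a path from $z$ to $z'$ is $D(\gamma)=B^{\theta_0}(z,z')-\omega(\gamma)$. It is a sum of nonnegative contributions from the steps of $\gamma$, and every site starts an infinite path of zero defect. The least defect $D(z,z')$ of a path from $z$ to $z'$ satisfies $\mathbb ED(z,z')=-\mathbb EA(z,z')$. Set
$$d_W(t,y)=\mathbb E\min\{D(\gamma):\gamma\text{ runs from }[0,W)_0\text{ to }[y,y+W)_t\},$$
with $\min\emptyset=\infty$.

**Lemma 4.** For every $q>0$,
$$d_W(t,y)\ge\frac q{h(q)}\big(\operatorname{dist}(y,tI(q))-W\big).$$

*Proof.* Suppose $\theta=(y-W)/t$ lies to the right of $I(q)$. If $\theta\ge1$, there is no admissible path. Otherwise $\Phi=B^{\theta_0}-B^\theta$ has nonnegative spatial increments. So an admissible path from $z$ to $z'$ satisfies
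$$D(\gamma)\ge\Phi(z,z')\ge\Phi((0,W),(t,y)).$$
The right side has mean $t\tau(\theta)$, and (3) applies. The case where $(y+W)/t$ lies to the left of $I(q)$ is symmetric. In the remaining case the claimed bound is nonpositive. ∎

## 3. Approximate convexity of exponential moments

**Proposition 5.** There are $\lambda_*>0$ and an integer $K\ge2$ with the following property. Let $\mathcal T$ be any nonempty deterministic family of paths from $0$ to $v=(n,y)$. Put
$$f=\max_{\gamma\in\mathcal T}A(\gamma),\qquad \phi(\lambda)=\lambda^{-1}\log\mathbb Ee^{\lambda f},\qquad \phi(0)=\mathbb Ef.$$
Then for $0<\lambda\le\lambda_*$,
$$\phi(\lambda)\le\phi(0)+C\lambda n,\tag{4}$$
$$2\phi(\lambda)\le\phi(0)+\phi(K\lambda)+C.\tag{5}$$

*Proof.* **Step 1: one coordinate.** This step follows ideas of [BL, BG]. Let $\psi$ be convex, nondecreasing and $s$-Lipschitz, with $s$ small. Primes in this step denote left derivatives. With $\operatorname{Ent}X=\mathbb E[X\log X]-\mathbb EX\log\mathbb EX$, we claim
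$$\operatorname{Ent}\big(e^{\psi(\omega)}\big)\le C\,\mathbb E\big[\psi'(\omega)^2e^{\psi(\omega)}\big].\tag{6}$$

We may assume $\psi(0)=0$. With $\Psi=\psi_+^2e^{\psi_+}$,
$$\operatorname{Ent}(e^\psi)\le\mathbb E[\psi e^\psi-e^\psi+1]\le\mathbb E\Psi+\mathbb E\psi_-^2.$$
Since $\mathbb P(\omega>0)>0$, we have $\mathbb E\psi_-^2\le\psi'(0)^2\,\mathbb E\omega^2\le C\,\mathbb E[\psi'^2e^\psi]$.

The function $\Psi$ is convex and vanishes on $(-\infty,0]$. It is therefore a nonnegative mixture of the functions $(\,\cdot-x)_+$ with $x\ge0$. By (H1),
$$\mathbb E\Psi\le b\,\mathbb E\Psi'\le2b\,\mathbb E[\psi_+\psi'e^\psi]+bs\,\mathbb E\Psi.$$
If $bs\le\frac12$, Cauchy–Schwarz gives $\mathbb E\Psi\le16b^2\,\mathbb E[\psi'^2e^\psi]$. This proves (6).

**Step 2: the tilted measure.** List, in order of time, the sites other than $v$ that lie on some path from $0$ to $v$. Let $P$ be the law of their weights. Let $Q$ be the probability measure proportional to $e^{sf}P$. Its relative entropy is $H(Q|P)=s^2\phi'(s)$. Let $\Gamma\in\mathcal T$ be the maximizing path, and put
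$$p_i=Q(i\in\Gamma\mid\omega_j,\ j\le i),\qquad \Sigma=\sum_iE_Qp_i^2=E_Q\sum_{i\in\Gamma}p_i\le n.$$

Under $Q$, given the earlier weights, $\omega_i$ has a density $\rho_i=e^{\psi_i}$ with respect to its original law. As a function of $\omega_i$, $f$ is convex, nondecreasing and $1$-Lipschitz, with left derivative at most $\mathbf 1\{i\in\Gamma\}$. Hence $\psi_i$ is convex (by Hölder's inequality), nondecreasing and $s$-Lipschitz, and $\psi_i'(\omega_i)\le sp_i$. The chain rule for entropy and (6) give
$$H(Q|P)\le Cs^2\Sigma,\qquad\text{that is,}\qquad\phi'(s)\le C\Sigma.\tag{7}$$
This proves (4).

**Step 3: a predictable signal.** Write $i\leadsto j$ if some path of positive length from $i$ to $j$ has only high interior sites. For a small $\alpha>0$, put
$$V_j=\alpha\sum_{i\leadsto j}p_i.$$
This depends only on weights earlier than $j$.

Under $Q$, the probability that a site is high, given the earlier weights, is at most $\mathbb E[e^{s\omega};\omega>0]/\mathbb Ee^{-s|\omega|}$. For small $s$ this is bounded by a constant less than $\vec p_c$. So if $j$ is $r$ time steps after $i$, then $i\leadsto j$ has probability at most $Ce^{-cr}$, given the weights up to $i$.

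Let $V_j^{(r)}$ be the part of $V_j$ coming from the at most $r+1$ sites $i$ at time lag $r$. Cauchy–Schwarz gives
$$E_Q\sum_j\big(V_j^{(r)}\big)^2\le C\alpha^2(r+1)^2e^{-cr}\Sigma.$$
By the triangle inequality in $L^2$,
$$E_Q\sum_jV_j^2\le C\alpha^2\Sigma.\tag{8}$$

If $i\in\Gamma$, then either $i\leadsto j$ for the next low site $j$ of $\Gamma$, or $i\leadsto v$. The expected number of sites with $i\leadsto v$ is at most $C$. Using $\min(1,V)\ge V-V^2$, we get
$$E_Q\sum_{j\in\Gamma,\ j\text{ low}}\min(1,V_j)\ge\alpha\Sigma-C\alpha-C\alpha^2\Sigma.\tag{9}$$

**Step 4: raising weights.** Sample the weights from $Q$. Given them, independently replace each low weight $\omega_j$, with probability $\min(1,V_j)$, by a fresh sample of $\omega$ conditioned to be positive. Let $Q'$ be the law of the new weights $(\omega_j')$. Evaluating the new weights on the old path $\Gamma$ and using (9),
$$E_{Q'}f\ge E_Qf+c\alpha\Sigma-C\alpha\ge\phi(0)+c\alpha\Sigma-C\alpha.$$

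Reveal the pairs $(\omega_j,\omega'_j)$ in order. Given the earlier pairs, $\omega'_j$ has a density $\rho'_j$ with $|\rho'_j-\rho_j|\le C\min(1,V_j)$. Here we used that $\rho_j\le1/\mathbb P(\omega>0)$ on $(-\infty,0]$, by monotonicity.

The function $\eta(r)=r\log r-r+1$ satisfies $\eta(r+d)\le C(\eta(r)+d^2)$ when $r,r+d\ge0$ and $d$ is bounded. The chain rule, convexity of relative entropy, (7) and (8) therefore give
$$H(Q'|P)\le C(s^2+\alpha^2)\Sigma.$$

By the Gibbs variational principle, $\phi(\lambda')\ge E_{Q'}f-H(Q'|P)/\lambda'$. Take $\lambda'$ small and $\alpha=c_1\lambda'$, with $c_1$ a small constant. For every $s\le c_1\lambda'$ we obtain
$$\phi(\lambda')\ge\phi(0)+c\lambda'\Sigma-C\lambda'.$$
By (7),
$$\phi'(s)\le C\,\frac{\phi(\lambda')-\phi(0)}{\lambda'}+C.$$
Put $\lambda'=K\lambda$ with $K$ large, and integrate over $s\in(0,\lambda)$. This gives $\phi(\lambda)-\phi(0)\le\frac12(\phi(K\lambda)-\phi(0))+C$, which is (5). ∎

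## 4. Scales and stopping times

Define
$$L(\lambda)=\sup_{v=(t,y):\ t\ge1,\ 0\le y\le t}\ \frac1{\lambda t}\log\mathbb Ee^{\lambda A(0,v)}.$$
By (2) and (4), $L(\lambda)\le C\lambda$ for $\lambda\le\lambda_*$.

Apply (5) to the family of all paths from $0$ to $Nv$. Use $\mathbb Ee^{\lambda A(0,Nv)}\ge(\mathbb Ee^{\lambda A(0,v)})^N$ and let $N\to\infty$. This gives
$$\frac1\lambda\log\mathbb Ee^{\lambda A(0,v)}\le\frac t2\big(L(K\lambda)-\tau(y/t)\big).\tag{10}$$
In particular, $L(\lambda)\le\frac12L(K\lambda)$.

Fix a constant $\lambda_0>0$ so small that
$$K\lambda_0\le\lambda_*,\qquad L(K\lambda_0)\le1,\qquad \lambda_0\le h(1),\qquad \mathbb Ee^{2K\lambda_0|\omega|}<\infty.$$
For $k\ge0$, let $q_k=2^{-k}$. Let $\lambda_k$ be the **largest** $\lambda\in\{\lambda_0K^{-j}:j\ge0\}$ with $L(K\lambda)\le q_k$. Put
$$u_k=1/\lambda_k,\qquad h_k=h(q_k),\qquad w_k=h_ku_k/q_k,\qquad W_k=\lceil w_k\rceil.$$
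Thus $u_k$ is a unit of weight, $u_k/q_k$ a unit of time, and $w_k$ a unit of width. By (3) and (10),
$$u_k\ge1,\qquad u_{k+1}\in\{u_k,Ku_k\},\qquad 1\le w_k\le w_{k+1},\qquad W_{k+1}\le2KW_k.\tag{11}$$

Let $\mathcal F_s$ be generated by the weights at times $0,\dots,s-1$. A *stopped path* from a window $J$ at time $0$ is an $\mathcal F_\sigma$-measurable path of length $\sigma$ starting in $J$, where $\sigma$ is a bounded stopping time.

**Lemma 6.** Let $\gamma$ be a stopped path from $J$, and let $o$ be a site at a negative time.

1. Let $\tilde A$ be $A$ plus a linear function of the displacement. Suppose $\mathbb Ee^{\lambda\tilde A(0,v)}\le1$ for all $v$, and $\mathbb E\tilde A(o,z)\ge-a$ for all $z\in J$. Then $\mathbb Ee^{\lambda\tilde A(\gamma)}\le e^{\lambda a}$.
2. If $\mathbb EA(o,z)\ge-a$ for all $z\in J$, then $\mathbb EA(\gamma)\le a$.

The same statements hold with time reversed.

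*Proof.* Let $\hat\gamma$ be the geodesic from $o$ to the start of $\gamma$, followed by $\gamma$. Its length is at most some deterministic $T$. Repeat this construction $N$ times, each time from the previous endpoint. The pieces are i.i.d., and the final endpoint has at most $(NT+1)^2$ possible values. Hence
$$\big(\mathbb Ee^{\lambda\tilde A(\hat\gamma)}\big)^N\le(NT+1)^2,$$
and so $\mathbb Ee^{\lambda\tilde A(\hat\gamma)}\le1$. Now condition on the weights at nonnegative times and apply Jensen's inequality to the initial geodesic. This proves part 1.

For part 2, take $\tilde A=A-C\lambda\cdot\text{length}$, apply Jensen's inequality, and let $\lambda\to0$. The proof with time reversed is identical. ∎

## 5. Flatness makes steering cheap

We first show that a coarse outline of a long geodesic can be followed cheaply in an independent environment.

**Lemma 7.** Let $t\ge1$ and $0\le y\le t$ be integers. There is a random variable $\Delta\in\{0,\dots,t\}$ with mean $y$ and the following property. Put $\rho=\mathbb E|\Delta-y|$. For every integer $W\ge1$, there is an integer random variable $Y$, coupled with $\Delta$, such that $\mathbb EY=y$, $|Y-\Delta|\le W$, and
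$$\mathbb E\,d_W(t,Y)\le2t\tau(y/t)+tL(K\lambda)+\frac C\lambda\sqrt{\rho/W}\qquad(0<\lambda\le\lambda_0).\tag{12}$$

*Proof.* Let $v=(t,y)$, and let $x_i$ be the position at time $it$ of the geodesic from $0$ to $Nv$. For an offset $r\in\{0,\dots,W-1\}$, put
$$S_i=\Big\lfloor\frac{x_i-iy+r}W\Big\rfloor,\qquad \Delta_i=x_{i+1}-x_i,\qquad Y_i=y+W(S_{i+1}-S_i).$$
The skeleton $S=(S_i)$ specifies a window of width $W$ at each time $it$.

For each possible value $\mathbf s$ of $S$, let $\mathcal T_{\mathbf s}$ be the family of paths from $0$ to $Nv$ through these windows. Define $f_{\mathbf s}$ and $\phi_{\mathbf s}$ as in Proposition 5. Jensen's inequality gives
$$\mathbb E[f_{\mathbf s}\mid S=\mathbf s]\le\phi_{\mathbf s}(\lambda)-\lambda^{-1}\log\mathbb P(S=\mathbf s).$$
Since $f_S=A(0,Nv)$, it follows that
$$\mathbb E\phi_S(\lambda)\ge\mathbb EA(0,Nv)-H(S)/\lambda,$$
where $H(S)$ is the Shannon entropy.

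Next, $\phi_{\mathbf s}(K\lambda)\le NtL(K\lambda)$. Also $-\phi_{\mathbf s}(0)=\mathbb E\min_{\mathcal T_{\mathbf s}}D$, which is at least the sum of the $d_W$-costs of the $N$ blocks. So (5) gives
$$\sum_{i<N}\mathbb E\,d_W(t,Y_i)\le-2\mathbb EA(0,Nv)+NtL(K\lambda)+2H(S)/\lambda+C.$$

Any integer random variable $X$ has entropy at most $C\sqrt{\mathbb E|X|}$, by comparison with a two-sided geometric law. Since $S_0=0$,
$$H(S)\le C\sum_i\sqrt{\mathbb E|S_{i+1}-S_i|}.$$

Now choose $r$ and $i$ uniformly at random. Given $\Delta_i$, the variable $Y_i$ is the mean-preserving random rounding of $\Delta_i$ to a neighboring point of $y+W\mathbb Z$. In particular, $W\,\mathbb E|S_{i+1}-S_i|=\mathbb E|\Delta_i-y|$. Divide by $N$ and use concavity of the square root. Finally, use (2) and let $N\to\infty$ along a subsequence on which the law of $\Delta_i$ converges. ∎

A *funnel* from width $W'$ to width $W$, of duration $t$ and cost $\eta$, is a deterministic window $J$ of width $W$ at time $t$ such that
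$$\mathbb E\max_{z\in[0,W')_0}\ \min_{z'\in J}D(z,z')\le\eta.$$
By stationarity, funnels can be composed, and their durations and costs add.

Let $\varepsilon\in(0,1)$; it will be chosen in Section 7. Until then, **all constants $c,C$ are independent of $\varepsilon$.** Choose positive integers $j_*$ and $M$ with $2^{-j_*}\le\varepsilon$ and $K^{j_*}2^{-M/4}\le\varepsilon$. Call $k$ *flat* if
$$k\ge M\quad\text{and}\quad h_{k-M}\le(1+2^{-M})h_{k+M}.$$
Put $\varepsilon_k=\varepsilon$ if $k$ is flat, and $\varepsilon_k=1$ otherwise.

**Proposition 8.** For each $k$ there is a funnel from width $W_{k+1}$ to width $W_k$, of duration $t=\lceil200Ku_k/q_k\rceil$ and cost $C\varepsilon_ku_k$.

*Proof.* Drop the index $k$ from $q,h,u,w,W$. Then $q/h=u/w$, $tq\le Cu$, and $200Kw\le th\le Cw$.

Let $y^-$ and $y^+$ be the smallest and largest integers of $tI(q_{k+M})$ if $k$ is flat, and of $tI(q)$ otherwise. With $U=(2K+1)W$,
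$$y^+-y^-\ge th/2-2\ge16U.$$
We first find integer random variables $Y^\pm$ with
$$\mathbb EY^\pm=y^\pm,\qquad\mathbb E\,d_W(t,Y^\pm)\le\eta:=C\varepsilon_ku.\tag{13}$$

**Step 1: any scale.** Apply Lemma 7 with $y=y^\pm$ and $\lambda=\lambda_k$. Combining it with Lemma 4,
$$\frac uw(\rho-Cw)\le\mathbb E\,d_W(t,Y)\le Cu+Cu\sqrt{\rho/w}.$$
Hence $\rho\le Cw$. This proves (13) when $k$ is not flat.

**Step 2: flat scales.** If $k$ is flat, then $w\ge2^{M-1}w_{k-M}\ge2^{M-1}$. Take $y=y^+$; the case $y^-$ is symmetric. The right endpoint of $tI(q_{k-M})$ exceeds $y^+$ by at most $2^{-M}th+1\le C2^{-M}w$.

Apply Lemma 7 with $\lambda_k$ and the smaller width $W'=\lceil2^{-M/2}w\rceil$, and apply Lemma 4 at level $q_{k-M}$. Since $\rho\le Cw$, we get
$$\mathbb E(\Delta-y^+)_+\le2W'+C2^{-M}w+\frac{h_{k-M}}{q_{k-M}}\,Cu\,2^{M/4}\le C2^{-M/2}w.$$
As $\mathbb E\Delta=y^+$, it follows that $\rho\le C2^{-M/2}w$.

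Now apply Lemma 7 with width $W$ and $\lambda=\lambda_{k+j_*}$:
$$\mathbb E\,d_W(t,Y)\le Cu\big(2^{-M}+2^{-j_*}+K^{j_*}2^{-M/4}\big)\le C\varepsilon u.$$
This proves (13).

**Step 3: two cheap displacements.** Write $d(y)=d_W(t,y)$, and choose $y_1$ with $d(y_1)\le\eta$. One of $y^\pm$ is at distance at least $8U$ from $y_1$. The corresponding $Y$ satisfies
$$\mathbb E\big[|Y-y_1|;\ |Y-y_1|\ge4U\big]\ge4U.$$
So there is $y_2$ with
$$|y_2-y_1|\ge4U,\qquad d(y_2)\le\eta\,|y_2-y_1|/(4U).$$
Suppose $y_2>y_1$; the other case is symmetric. Put $N=\lfloor(y_2-y_1)/U\rfloor-1$. Then $N\ge3$ and $d(y_2)\le(N-1)\eta$.

For $1\le j\le N$, let $\pi_j$ minimize the defect from $[jU,jU+W)_0$ to $[jU+y_1,jU+y_1+W)_t$. Sorting these paths pointwise preserves their endpoints and their total defect. We may therefore assume $\pi_1\le\dots\le\pi_N$.

Let $\beta$ minimize the defect from $[0,W)_0$ to $[y_2,y_2+W)_t$. It starts to the left of all the $\pi_j$ and ends to their right. Its first meeting times with them satisfy $s_1\le\dots\le s_N$.

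For $j<N$, follow $\pi_j$ until time $s_j$, then $\beta$ until time $s_{j+1}$, then $\pi_{j+1}$. This path joins two windows displaced by $y_1+U$. The pieces of $\beta$ used for different $j$ share no step. Averaging over $j$ gives
$$d(y_1+U)\le2d(y_1)+\frac{d(y_2)}{N-1}\le3\eta.$$

**Step 4: the funnel.** We now have $y$ with $d(y)+d(y+U)\le4\eta$. Take minimizing paths from $[-W,0)_0$ and from $[U-W,U)_0$ to the common window $J=[y+U-W,y+U)_t$.

Every $z\in[0,2KW)_0$ lies between these two paths. From $z$, follow a zero-defect path until it meets one of them, and then follow that one. If it meets neither, it ends between them, and hence in $J$. This gives a funnel of cost $4\eta$. Since $W_{k+1}\le2KW$, the proof is complete. ∎

There is also a funnel from width $W_0$ to width $1$, of duration $W_0$ and cost $C$. Composing, we get a funnel from width $W_k$ to width $1$, whose cost $a_k\ge1$ and duration $T_k$ satisfy
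$$a_k=C\Big(1+\sum_{i<k}\varepsilon_iu_i\Big),\qquad cu_k/q_k\le T_k\le Cu_k/q_k.\tag{14}$$
Since $\mathbb ED(z,z')=-\mathbb EA(z,z')$, translation invariance yields:

**(F)** For every window $J$ of width $W_k$, there are sites $o$ and $o'$, respectively $T_k$ steps before and after $J$, such that $\mathbb EA(o,z)\ge-a_k$ and $\mathbb EA(z,o')\ge-a_k$ for all $z\in J$.

## 6. Steering cannot be cheap

**Lemma 9.** $\log w_k\le\log(u_k/q_k)\le Ca_k$.

*Proof.* The first inequality holds because $h_k\le1$.

Choose $b_1>\max g$ with $\mathbb P(\omega>b_1)>0$. Let $r=\lfloor c\log W_k\rfloor$ with $c$ small, and fix a path from $0$ to $(r,\lfloor\theta_0r\rfloor)$. Its $W_k$ translates starting in $[0,W_k)_0$ are disjoint. With probability at least $1-e^{-\sqrt{W_k}}$, one of them has all its weights above $b_1$. The best translate therefore has expected excess at least $cr-C$. By (F) and Lemma 6(2), $\log w_k\le Ca_k$.

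Also $\log(h_i/h_{i+1})\le\varepsilon_i$, by (3) and the definition of flatness. So $\log(1/h_k)\le Ca_k$. Finally, $u_k/q_k=w_k/h_k$. ∎

**Proposition 10.** There are $c,m_0>0$, independent of $\varepsilon$, with the following property. If $k<k'$ and $m=\log(w_{k'}/w_k)\ge m_0$, then
$$a_{k'}\ge c\,u_k\,m.$$

*Proof.* If $\lambda_k=\lambda_0$, this follows from Lemma 9. So assume $\lambda_k\le\lambda_0/K$, and drop the index $k$ from $\lambda,u,q,h,w$.

Suppose that $a_{k'}\le c_0um$, where $c_0\le1$ is a small constant and $m$ is large. We will show that $L(K^2\lambda)\le q$, contradicting the maximality of $\lambda_k$. Set
$$\mu=\frac q{2h}=\frac u{2w},\qquad T=\Big\lceil\frac{mu}q\Big\rceil,\qquad R=\lceil m^3w\rceil,\qquad \lambda'=K^2\lambda,\qquad\Theta=\frac m{8\lambda'}.$$

**Step 1: a maximal inequality.** By (3) and (10), for $v=(t,y)$,
$$\mathbb EA(0,v)\le\lambda^{-1}\log\mathbb Ee^{\lambda A(0,v)}\le qt-\mu|\bar x(v)|.\tag{15}$$
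Write $\Delta t$ and $\Delta\bar x$ for the increments of $t$ and $\bar x$ along a path, and put $A^\pm=A\pm\mu\Delta\bar x-q\Delta t$. Then $\mathbb Ee^{\lambda A^\pm(0,v)}\le1$ for all $v$.

For $J$ and $o$ as in (F) at scale $k$, (14) and (15) give
$$\mathbb EA^\pm(o,z)\ge-2(a_k+qT_k)\ge-Cum\qquad(z\in J).$$
Stop when some path from $J$ first has $A^\pm\ge\xi$, truncating at a finite time that then tends to infinity. Lemma 6(1) gives
$$\mathbb P(\text{some path starting in }J\text{ has }A^\pm\ge\xi)\le e^{Cm-\lambda\xi}.$$
The same bound holds for paths ending in $J$.

Partition the sites at times $0$ and $T$ into windows of width $W_k$, and note that $\lambda\mu W_k\ge\frac12$. A union bound gives an event $\mathcal G$, of probability at least $1-e^{-m}$, on which the following holds. Every path that starts or ends at a site $z$ at time $0$ or $T$ satisfies
$$A(\gamma)\le q\Delta t-\mu|\Delta\bar x|+Cum+\tfrac\mu8|\bar x(z)|.\tag{16}$$

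**Step 2: wide paths are costly.** Let $J_j(s)$ be the window of sites at time $s$ with $(2j-1)R\le\bar x<(2j+1)R$. It has width $2R$.

For a path $\gamma$ from $J_0(0)$, let $\operatorname{ex}(\gamma)$ be the maximum of $|\bar x|$ along it. Call $\gamma$ *narrow* if $\operatorname{ex}(\gamma)\le8R$, and *wide* otherwise. Let $\mathcal B$ be the event that some wide path of length at most $T$ has
$$A(\gamma)\ge-\tfrac\mu4\operatorname{ex}(\gamma).\tag{17}$$
We claim that $\mathbb P(\mathcal B)\le2e^{-m}$.

Concatenate $\lceil T/T_k\rceil\le Cm$ copies of one displacement from (F). This gives a vector $v$ with time coordinate in $[T,CT]$ and $\mathbb EA(0,v)\ge-Cum^2$. By (15), $\mathbb EA(0,v)_+\le Cum$. So, by Markov's inequality, $A(0,v)\ge-Cum^2$ with probability at least $\frac12$.

On $\mathcal B$, stop at the first time a wide path satisfies (17), and extend that path by a geodesic with displacement $v$. Call the result $\gamma'$. Let $r>8R$ be the maximum of $|\bar x|$ along $\gamma'$ during $[0,T]$. With conditional probability at least $\frac12$,
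$$A(\gamma')\ge-\tfrac14\mu r-Cum^2.$$

On the other hand, split $\gamma'$ at the site attaining $r$ and at time $T$. On $\mathcal G$, (16) applies to all three pieces and gives
$$A(\gamma')\le Cum-\mu(r-R)+\tfrac\mu8(R+2r)\le Cum-\tfrac12\mu r.$$
Since $\mu r/4\ge um^3$, the two bounds are incompatible for large $m$. Hence $\frac12\mathbb P(\mathcal B)\le\mathbb P(\mathcal G^c)$, as claimed.

**Step 3: gains are rare.** Let $X_s$ be the largest excess of a narrow path of length $s$, so that $X_0=0$. Let $\mathcal U$ be the event that $X$ leaves $(-\Theta,\Theta)$ by time $T$, and that its first exit is upward.

Take $N=\lfloor e^{m/2}\rfloor$ spatial translates of $X$, spaced $17R$ apart. They are independent. For large $m$, their starting windows all lie in one window $J^*$ of width $W_{k'}$. Let $X^*$ be the maximum of the $N$ processes.

Let $\Omega$ be the largest value of $|A|$ on a single step of a path of length at most $T$ from $J^*$. By Lemma 9, there are at most $e^{Ca_{k'}}$ such steps. Since $2\lambda'\le2K\lambda_0$, a union bound and Jensen's inequality give
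$$\mathbb E\Omega\le Ca_{k'},\qquad \mathbb Ee^{2\lambda'\Omega}\le e^{C\lambda'a_{k'}}.$$
We fix $c_0$ so small that
$$a_{k'}+\mathbb E\Omega\le\Theta/3,\qquad\mathbb Ee^{2\lambda'\Omega}\le e^{m/8}.\tag{18}$$

Stop $X^*$ when it leaves $(-\Theta,\Theta)$, or at time $T$. Let $p^*$ be the probability of an upward exit. A narrow path always has a narrow one-step extension, so the stopped value is at least $-\Theta-\Omega$. By Lemma 6(2) and (F) at scale $k'$,
$$\Theta p^*-\Theta(1-p^*)-\mathbb E\Omega\le a_{k'}.$$
So $p^*\le\frac23$. If any of the $N$ translates of $\mathcal U$ occurs, then $X^*$ exits upward. Therefore $(1-\mathbb P(\mathcal U))^N\ge\frac13$, and
$$\mathbb P(\mathcal U\cup\mathcal B)\le Ce^{-m/2}.\tag{19}$$

**Step 4: renewal.** Let $\sigma\ge1$ be the first time $s$ at which $|X_s|\ge\Theta$, or a wide path of length $s$ satisfies (17), or $s=T$. Let $\zeta_j$ be the largest excess of a path from $J_0(0)$ to $J_j(\sigma)$, and put
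$$\Xi=\sum_je^{\lambda'\zeta_j}.$$

Remove the last step from such a path. If what remains is narrow, then $|j|\le5$ and its excess is below $\Theta$. If what remains is wide, its excess is at most
$$-\tfrac14\mu R\max(8,2|j|-2)\le-\Theta(1+|j|).$$
So we always have $\Xi\le Ce^{m/8+\lambda'\Omega}$.

If $\sigma<T$ and neither $\mathcal U$ nor $\mathcal B$ occurs, then $X_\sigma\le-\Theta$. In that case the same reasoning, without removing a step, gives $\Xi\le Ce^{-m/8}$. By Cauchy–Schwarz, (18) and (19),
$$\mathbb E\big[\Xi e^{-m\sigma/T}\big]\le Ce^{-m/8}+Ce^{m/8+m/16}\big(e^{-m/4}+e^{-m}\big)\le1$$
for large $m$.

Let $Z(n)=e^{-mn/T}\,\mathbb E\max_\gamma e^{\lambda'A(\gamma)}$, where $\gamma$ ranges over paths of length $n$ from $J_0(0)$. For $n\ge T$, split each path at time $\sigma$. The weights from time $\sigma$ on are independent of $\mathcal F_\sigma$, and each $J_j(\sigma)$ is a translate of $J_0(0)$. Hence
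$$Z(n)\le\mathbb E\big[\Xi e^{-m\sigma/T}Z(n-\sigma)\big]\le\max_{n'<n}Z(n').$$
So $Z$ is bounded. By supermultiplicativity, $\lambda'L(\lambda')\le m/T\le\lambda q$. Thus $L(K^2\lambda)\le q$, which is the required contradiction. ∎

## 7. Proof of Theorem 1

Let $l=\lceil8m_0\rceil$, and fix a large integer $N$. Set $k_0=N$. While $k_j\ge l$, let $k_{j+1}$ be the largest $k\le k_j-l$ with $u_k<u_{k_j}$, or $0$ if there is none. The process ends at some $k_r<l$. By (11),
$$u_{k_{j+1}}\ge K^{-l}u_{k_j}\quad(j<r),\qquad u_{k_{j+1}}\le\tfrac12u_{k_j}\quad(j<r-1).\tag{20}$$

Consider the integer interval $[k_{j+1},k_j)$, of size $l_j\ge l$. If at least half of its indices are not flat, then $l_j\le2\sum_{k_{j+1}\le i<k_j}\varepsilon_i$.

Otherwise at least half are flat. Each flat $i$ has $w_{i+1}/w_i\ge\frac43$, so
$$\log(w_{k_j}/w_{k_{j+1}})\ge l_j/8\ge m_0.$$
Proposition 10 and (20) then give $l_j\le Ca_{k_j}/u_{k_j}$.

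By (14) and the geometric decrease in (20),
$$\sum_{j<r}\frac{a_{k_j}}{u_{k_j}}\le C+C\sum_{i<N}\varepsilon_i\sum_{j<r:\ k_j>i}\frac{u_i}{u_{k_j}}\le C+C\sum_{i<N}\varepsilon_i.$$
Summing the bounds on $l_j$, we obtain
$$N\le C_*\big(1+\varepsilon N+\#\{i<N:i\text{ is not flat}\}\big),$$
where $C_*\ge1$ does not depend on $\varepsilon$.

Now choose $\varepsilon=1/(2C_*)$. This fixes $M$. At least $cN-C$ indices $i\in[M,N)$ are not flat, and each of them satisfies
$$\log(h_{i-M}/h_{i+M})\ge\log(1+2^{-M}).$$
Summing over these indices gives $2M\log(h_0/h_{N+M})\ge cN-C$. Hence $h(q)\le Cq^c$ for all $q>0$, uniformly in $\theta_0\in[\delta,1-\delta]$.

Finally, $|\theta-\theta_0|\le h(q)$ whenever $q>\tau(\theta)$. So $\tau(\theta)\ge c|\theta-\theta_0|^p$ for some $p$, which we may increase to be at least $2$. ∎

## 8. Proofs of Theorem 2 and Corollary 3

Given Theorem 1, these follow by the methods of Alexander [Al] and Newman–Piza [NP]. We give the details. For Theorem 2, take $\theta_0=y/n$.

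**A lower bound on $A(0,v)$.** Let $r=\lceil\sqrt n\,\rceil$, and let $F$ be the least concave majorant of $x\mapsto\mathbb EA(0,(r,x))$ on $[0,r]$. For $N$ with $Nr\theta_0\in\mathbb Z$, sum over the positions of a path at multiples of $r$ and use (4):
$$\mathbb Ee^{\lambda A(0,(Nr,Nr\theta_0))}\le(r+1)^N\exp\big(\lambda NF(r\theta_0)+C\lambda^2rN\big).$$
Take $\lambda=r^{-1/2}$ and let $N\to\infty$. By (2) and Jensen's inequality, $F(r\theta_0)\ge-C\sqrt r\log r$.

The value $F(r\theta_0)$ is a convex combination of two values of the original function. So $v=\alpha_1v_1+\alpha_2v_2$ for some admissible vectors $v_i=(r,y_i)$ and real $\alpha_i\ge0$, with
$$\sum_i\alpha_i\,\mathbb EA(0,v_i)\ge-Cn^{4/5}.$$
Concatenate $\lfloor\alpha_i\rfloor$ geodesics with displacement $v_i$, for $i=1,2$, and one remaining geodesic of length at most $2r$.

This bounds $A(0,v)$ below by a sum of $O(\sqrt n)$ independent variables, with total mean at least $-Cn^{4/5}$. Divided by $r$, these variables have uniformly bounded exponential moments. Bernstein's inequality gives
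$$\mathbb P\big(A(0,v)<-Cn^{4/5}\big)\le Ce^{-cn^{1/10}}.$$

**Transversal fluctuations.** By (2), (4) and a union bound, the following holds with probability at least $1-Ce^{-cn^{3/5}}$. Every site $z=(t,x)\ne0$ between $0$ and $v$ satisfies
$$A(0,z)\le-t\tau(x/t)+n^{4/5},\qquad A(z,v)\le n^{4/5}.$$
On this event together with $A(0,v)\ge-Cn^{4/5}$, Theorem 1 shows that each such site on a geodesic satisfies
$$c\,|x-\theta_0t|^p\,n^{1-p}\le t\tau(x/t)\le Cn^{4/5}.$$
This proves part 1.

**Variance.** Let $\Gamma$ be a geodesic from $0$ to $v$, with its last site removed. The indicators $\mathbf 1\{\omega_z>0\}$ are independent. Replacing a low weight on $\Gamma$ by an independent high weight increases $G(0,v)$ by at least $c$ on average. Bessel's inequality therefore gives
$$\operatorname{Var}G(0,v)\ge c\sum_z\mathbb P(z\in\Gamma,\ z\text{ low})^2.$$
The strip in part 1 has at most $Cn^{2-\kappa}$ sites. By (1) and part 1, the probabilities above sum to at least $cn$ over that strip. Cauchy–Schwarz gives $\operatorname{Var}G(0,v)\ge cn^\kappa$. ∎

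**Proof of Corollary 3.** Take $\theta_0=\frac12$. By symmetry $g'(\frac12)\le0$, so Theorem 1 gives $\mu_0-\mu_t\ge ct^p$. By (4) and Markov's inequality,
$$\mathcal J_t(\mu_0)\ge\sup_{0<\lambda\le\lambda_*}\big(\lambda(\mu_0-\mu_t)-C\lambda^2\big)\ge c(\mu_0-\mu_t)^2.$$
The paper [ABGS] omits the first site of a path rather than the last. This changes neither the geodesics nor the law of $G(0,v)$. ∎
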